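\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Remark}{\medskip\noindent{\it Remark.}\quad}
\def\theenumi{\roman{enumi}}
\def\labelenumi{(\theenumi)}

\begin{document}
\title{The uniqueness threshold of the hard hexagon model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The hard-core lattice gas on the triangular lattice is shown to have exactly one Gibbs measure for every activity below $z_c=(11+5\sqrt5)/2$, and more than one for every activity above it. Below $z_c$ the effect of an arbitrary change of boundary condition on a box decays exponentially. The proof rests on a conserved particle number, with integer spectrum, built from Baxter's transfer matrices.
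\end{abstract}
\maketitle

\section{Introduction}
Let $z$ be a positive number. Make $\Z^2$ into the triangular lattice by joining each site $u$ to $u\pm(1,0)$, $u\pm(0,1)$ and $u\pm(1,1)$. A configuration $\sigma=(\sigma_u)$ of zeros and ones is called admissible if $\sigma_u\sigma_{u'}=0$ for all neighbours $u,u'$. The hard hexagon model gives it the weight $z^{|\sigma|}$, where $|\sigma|=\sum_u\sigma_u$ is the number of particles. Each row satisfies $\sigma_j+\sigma_{j+1}\le1$. This is the case $(k,l)=(1,2)$ of the admissible sequences of Feigin, Jimbo, Loktev, Miwa and Mukhin \cite{FJLMM}. Summing over such sequences $(\sigma_0,\sigma_1,\dots)$ gives the Rogers--Ramanujan functions
\[
G(x)=\sum_\sigma x^{\sum_j(j+1)\sigma_j},\qquad
H(x)=\sum_\sigma x^{\sum_j(j+2)\sigma_j}.
\]

These sums entered statistical mechanics through Baxter \cite{B1,B2}. He expressed the free energy and the $1$-point functions of the model in terms of them, and located a phase transition at
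\[
z_c=\frac{11+5\sqrt5}2=11.09\ldots .
\]
To speak of \emph{the} $1$-point function below $z_c$, one must know that the boundary condition is forgotten in a large volume. Baxter's derivation relies on assumptions of this kind; see \cite[\S3.4.1]{PS}. The best bounds for uniqueness of the Gibbs measure that we know are $z<0.76$, due to Weitz \cite{W}, and $z<0.96$, due to Sinclair, Srivastava, \v Stefankovi\v c and Yin \cite{SSSY}. Phase coexistence at sufficiently large $z$ is classical; see \cite{MSS} and the references there.

In this paper we prove that $z_c$ is the exact uniqueness threshold. For every $z<z_c$ we obtain strong spatial mixing on boxes: if the boundary condition is changed arbitrarily on a set $D$, then the spin at $u$ is affected with probability at most
\[
Ce^{-c\,d(u,D)}.
\]
For every $z>z_c$ the Gibbs measure is not unique.

The first statement does not follow from Baxter's formulas, even if they and a spectral gap of the transfer matrix are taken for granted. Those concern special boundary conditions. An arbitrary boundary condition on a square of side $L$ can change probabilities by a factor $e^{CL}$, whereas a gap gains only $e^{-cL}$, and $c\to0$ as $z\to z_c$. For the random-cluster model, monotonicity carries information from the transfer matrix to Gibbs measures \cite{DGHMT}. The triangular lattice is not bipartite, and no such monotonicity is known here.

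Our method is as follows. The winding number of the transfer matrix over one imaginary period of the spectral parameter is an operator $\cN$ with integer spectrum. We show that $\cN$ is a sum of exponentially localized terms. An integer spectrum cannot move when $z$ varies. Hence, for all $z<z_c$, the operator $\cN$ is conjugate, by a unitary that preserves locality, to its value $\sum_j\sigma_j$ at $z=0$. Thus \emph{all} states, and not just the low-lying ones, are created from the leading eigenvector by localized operators. Together with positivity, this shows that a cylinder of circumference $N$ forgets any boundary condition within a distance $O(\log^2N)$. A coupling argument transfers the result to the plane.

Several ingredients are borrowed. The functional relation \eqref{BP}, and the description of eigenvalues by their zeros, are due to Baxter and Pearce \cite{BP}. The unitary is a version of the quasi-adiabatic continuation of Hastings and Wen \cite{HW,BMNS}. Proposition \ref{prop:hyp} is modelled on Nelson's hypercontractivity. The treatment of boundary layers is suggested by \cite{MOS}, and the last step is the argument of Dobrushin and Shlosman \cite{DS}. We do not treat the point $z=z_c$, and we do not classify the Gibbs measures above it.

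Section \ref{sec:2} introduces the transfer matrices and states the results. Section \ref{sec:3} reduces the main theorem to a statement on cylinders, which is proved in Section \ref{sec:4}. Section \ref{sec:5} deals with $z>z_c$.

\section{The model and its transfer matrices}\label{sec:2}

\subsection{Boxes and rows}
Let $\Lambda\subset\Z^2$ be finite, and let $\eta$ be any configuration of zeros and ones outside $\Lambda$. Consider the admissible configurations in $\Lambda$ with no particle adjacent to a particle of $\eta$. Let $\mu_\Lambda^\eta$ be the probability measure on them proportional to $z^{|\sigma|}$. A \emph{Gibbs measure} is a law on admissible configurations of $\Z^2$ with these conditional laws. A \emph{box} is a product of two finite intervals. Distances $d(\cdot,\cdot)$ are taken in the maximum norm. The letters $C,c$ denote positive constants that may depend on $z$, but never on a size or a boundary condition.

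Let $\cH$ be the space with orthonormal basis the admissible cyclic rows $(\sigma_j)_{j\in\Z_N}$. The transfer matrix of the model is
\[
T_{\sigma'\sigma}=z^{(|\sigma|+|\sigma'|)/2}\prod_j(1-\sigma_j\sigma'_j)(1-\sigma_j\sigma'_{j+1}).
\]
It is primitive, since every row is compatible with the empty row. Let $\lambda$ be its Perron eigenvalue and $\psi$ its positive unit eigenvector, and set $P=T/\lambda$.

\subsection{The operators $t(v)$}
For $0<|p|<1$ set
\[
[v]=\sin\frac{\pi v}5\prod_{n\ge1}\Bigl(1-2p^n\cos\frac{2\pi v}5+p^{2n}\Bigr),\qquad
\tau=\frac{[2]}{[1]},\qquad z=\tau^5 .
\]
We call $p<0$ regime I and $p>0$ regime II. The function $[v]$ is odd and $[5-v]=[v]$. Let $\varpi$ be its smallest zero on the positive imaginary axis. Its zeros form the lattice $5\Z+\varpi_0\Z$, where $\varpi_0=(5+\varpi)/2$ in regime I and $\varpi_0=\varpi$ in regime II. We need two identities:
\begin{align}
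\frac{[2-v][2+v]}{[2]^2}-\frac{[1-v][1+v]}{[1]^2}&=\frac{[v]^2}{[1][2]},\label{id1}\\
\frac{[1+v][2+v]}{[1][2]}-\frac{[1-v]^2}{[1]^2}&=\frac{[2][v][2-v]}{[1]^3}.\label{id2}
\end{align}
In each, all terms are theta functions of order two with the same multipliers, and the two sides agree at $v=0,\pm1$.

List the corners $a,b,c,d$ of a face counterclockwise from the lower left. Baxter's weight $\omega(a,b,c,d|v)$ vanishes if two cyclically consecutive corners are occupied. Its other values are
\begin{gather*}
\omega_1=\omega(0000)=\frac{[2-v]}{[2]},\qquad
\omega_2=\omega(1000)=\omega(0010)=\frac{[1+v]}{[1]},\\
\omega_3=\omega(0100)=\omega(0001)=\frac{[v]}{\sqrt{[1][2]}},\\
\omega_4=\omega(1010)=\frac{[1-v]}{[1]},\qquad
\omega_5=\omega(0101)=\frac{[2+v]}{[2]}.
\end{gather*}
We normalize it by
\[
W=r\,\omega,\qquad r(v)=\frac{\omega_1}{\omega_4\omega_5}=\frac{[1][2-v]}{[1-v][2+v]},
\]
and put
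\[
t(v)_{\sigma'\sigma}=\prod_{j\in\Z_N}W(\sigma_j,\sigma_{j+1},\sigma'_{j+1},\sigma'_j|v).
\]
On admissible faces $\omega(a,b,c,d|1)=(1-ac)\tau^{-1+2(a+c)+(b+d)/2}$. Therefore
\begin{equation}\label{Tt}
T=\lim_{v\to1}(r\omega_1)^{-N}t(v).
\end{equation}
We quote from \cite[Chapter 14]{B2} that the matrices $t(v)$ commute for all $v$. (Our $v$ is a constant multiple of Baxter's spectral parameter. A change of sign of $\omega_3$ only conjugates $t$ by $(-1)^{|\sigma|}$.)

\begin{lem}\label{lem:local}
Write $e=a+c-b-d$.
\begin{enumerate}
\item If $(a,b,c)$ and $(a,b',c)$ are admissible strings, then
\[
\sum_dW(a,b,c,d|v)\,W(a,b',c,d|-v)=\delta_{bb'}.
\]
\item $W(a,b,c,d|v)=(-\tau^{1/2})^{e}\,W(b,a,d,c|-1-v)$.
\item $W$ has period $5$, and is multiplied by $e^{4\pi ie/5}$ under $v\mapsto v+\varpi_0$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $r(v)r(-v)=[1]^2/([1+v][1-v])$, so (i) reduces to \eqref{id1}. Since $r(-1-v)=r(v)$, (ii) is read off from the list of weights. Part (iii) follows from $[v+5]=-[v]$ and $[v+\varpi_0]=\mathrm{const}\cdot e^{-2\pi iv/5}[v]$.
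\end{proof}

The sum of the exponents $e$ along a row telescopes. Hence $t(v)$ is elliptic with periods $5$ and $\varpi_0$, and
\begin{equation}\label{adj}
t(v)^{\mathsf T}=t(-1-v),\qquad t(v)^*=t(-1-\bar v).
\end{equation}
In particular the $t(v)$, $T$ and $T^{\mathsf T}$ have a common orthonormal eigenbasis. It follows that $\|P\|=1$ and $P^{\mathsf T}\psi=\psi$.

Consider an open row of $n$ faces, and fix the spins on its two vertical end edges. The product of the weights is a matrix $W^{(n)}(v)$, acting from the remaining lower spins to the remaining upper spins.

\begin{lem}\label{lem:small}
For $2\le\re v\le9/4$ we have $\|W^{(n)}(v)\|\le Ce^{-cn}$.
\end{lem}
\begin{proof}
If $\re v=\pm5/2$, then $\bar v\equiv-v$ modulo $5$. By Lemma \ref{lem:local}(i), the matrix $W(a,b,c,d|v)$ with indices $b,d$ is then unitary. Adding the $n$ faces one at a time, from right to left, exhibits $W^{(n)}$ as a submatrix of a product of unitary matrices. So its norm is at most $1$. If $\re v=3/2$, Lemma \ref{lem:local}(ii) reduces us to this case for the mirror image of the row, up to a factor at most $\max(\tau,\tau^{-1})$.

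In the strip $3/2\le\re v\le5/2$ the matrix $W^{(n)}$ is holomorphic, and its norm has period $\varpi$. It vanishes to order $n$ on $2+\varpi\Z$, because $r$ vanishes there. Apply the Schwarz lemma in the strip, at the zero nearest to $v$.
\end{proof}

\subsection{The limit $x\to0$}\label{subsec:limit}
Put $q=e^{-2\pi/|\varpi|}$ and $\zeta=q^v$. Set $x=-q^{1/2}$ in regime I and $x=q$ in regime II, and write $s=|x|^{1/2}$. Let
\[
Q(x)=\prod_{n\ge1}(1-x^n),\qquad
E_k(\zeta)=Q(x^k)\prod_{n\ge1}(1-x^{k(n-1)}\zeta)(1-x^{kn}/\zeta),
\]
and $E=E_5$. The Rogers--Ramanujan identities say that $E(x)=H(x)Q(x)$ and $E(x^2)=G(x)Q(x)$.

By Jacobi's imaginary transformation, $[v]$ is a constant multiple of $q^{v^2/5-v/2}E(\zeta)$ in regime I, and of $q^{v^2/10-v/2}E(\zeta)$ in regime II. Hence
\begin{equation}\label{zx}
z=-x\,\frac{H(x)^5}{G(x)^5}\quad\text{(I)},\qquad\qquad z=\frac1x\,\frac{G(x)^5}{H(x)^5}\quad\text{(II)}.
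\end{equation}
As $p\to0$ we have $z\to(2\cos\frac\pi5)^5=z_c$. By continuity, every $z<z_c$ occurs in regime I and every $z>z_c$ occurs in regime II.

Up to a common factor, which does not affect $W$, and a factor $\zeta^{e/5}$ (I) or $\zeta^{-2e/5}$ (II), the weights are as follows.
\[
\renewcommand{\arraystretch}{2.2}
\begin{array}{c|ccccc}
&\omega_1&\omega_2&\omega_3&\omega_4&\omega_5\\ \hline
\mathrm{I}&\dfrac{E(x\zeta)}{E(x)}&\dfrac{E(x^2\zeta)}{E(x^2)}&\dfrac{sE(\zeta)}{\sqrt{E(x)E(x^2)}}&\dfrac{E(x^2/\zeta)}{E(x^2)}&\dfrac{\zeta E(x/\zeta)}{E(x)}\\
\mathrm{II}&\dfrac{E(x^2/\zeta)}{E(x^2)}&\dfrac{E(x\zeta)}{E(x)}&\dfrac{sE(\zeta)}{\zeta\sqrt{E(x)E(x^2)}}&\dfrac{\zeta E(x/\zeta)}{E(x)}&\dfrac{E(x^2\zeta)}{\zeta E(x^2)}
\end{array}
\]
For imaginary $v$ write $\zeta=e^{i\varphi}$. The table shows that, in each regime, $W$ is a smooth function of $\varphi\in\mathbb R$ and $s\in[0,1)$, \emph{including} $s=0$. At $s=0$ the weight of an admissible face is zero if $b\ne d$, and has modulus one if $b=d$. The matrix $t$ is then the cyclic shift multiplied by $\zeta^{\cN_0-\nu N}$, where
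\begin{equation}\label{N0}
\begin{aligned}
&\nu=1,&&\cN_0=\textstyle\sum_j\sigma_j&&\text{(I)},\\
&\nu=1/3,&&\cN_0=N/3-\textstyle\sum_j\sigma_j+\sum_j\sigma_j\sigma_{j+2}&&\text{(II)}.
\end{aligned}
\end{equation}

In regime II we always assume that $3$ divides $N$. Two consecutive particles at distance $g$ contribute $2/3$ to $\cN_0$ if $g=2$, and $g/3-1$ if $g\ge3$. So the kernel of $\cN_0$ is spanned by the three rows in which every third site is occupied. Let $\psi^0$ be their normalized sum. In regime I let $\psi^0$ be the empty row, which spans the kernel.

\begin{lem}\label{lem:limit}
For fixed $N$, we have $\psi\to\psi^0$ as $s\to0$.
\end{lem}
\begin{proof}
In regime I, $z\to0$ and $T$ tends to the projection on the empty row. In regime II, $z\to\infty$. Two adjacent rows form a band of $2N$ triangles, and each particle lies in three of them. So $|\sigma|+|\sigma'|\le2N/3$, with equality only if each triangle contains a particle. Hence $z^{-N/3}T$ tends to a matrix that permutes the three rows above cyclically and kills all other rows. Its only nonnegative unit eigenvector of eigenvalue $1$ is $\psi^0$.
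\end{proof}

\subsection{Main result}
\begin{thm}\label{thm:main}
Let $0<z<z_c$. There are $C,c>0$ with the following property. Let $\Lambda$ be any box, and let $\eta,\eta'$ be any two configurations outside $\Lambda$, differing on a set $D$. Then there is a coupling $(\sigma,\sigma')$ of $\mu_\Lambda^\eta$ and $\mu_\Lambda^{\eta'}$ such that
\[
\operatorname{Prob}(\sigma_u\ne\sigma'_u)\le Ce^{-c\,d(u,D)}\qquad(u\in\Lambda).
\]
In particular the Gibbs measure is unique.
\end{thm}

\begin{thm}\label{thm:ord}
For every $z>z_c$ there is more than one Gibbs measure.
\end{thm}

Theorem \ref{thm:main} is proved in Sections \ref{sec:3} and \ref{sec:4}, and Theorem \ref{thm:ord} in Section \ref{sec:5}. The proof of the former also gives the following.

\begin{cor}\label{cor}
Let $0<z<z_c$.
\begin{enumerate}
\item There is $L$ such that the Markov chain which resamples the intersection of $\Lambda$ with a uniformly chosen $L\times L$ square meeting $\Lambda$ has mixing time $O(|\Lambda|\log|\Lambda|)$, uniformly over all boxes and boundary conditions.
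\item Let $x\in(-1,0)$ be given by \eqref{zx}, and let
\begin{equation}\label{Xi}
\Xi=\frac{H(x)^3}{G(x)^2}\cdot\frac{Q(x^2)^2Q(x^3)^3Q(x^5)^2}{Q(x)Q(x^6)^6}
\end{equation}
be Baxter's partition function per site. For every box and every boundary condition,
\[
\Bigl|\mu_\Lambda^\eta(\sigma_u=1)-z\frac{d\log\Xi}{dz}\Bigr|\le Ce^{-c\,d(u,\Lambda^c)}.
\]
\end{enumerate}
\end{cor}

\Remark The restriction to regular shapes is not expected to be removable. Deleting one sublattice leaves the honeycomb lattice, whose critical activity is found numerically to be smaller than $z_c$.

\section{Boxes and cylinders}\label{sec:3}
This section is purely probabilistic. Throughout it $z<z_c$.

\subsection{Walls}
The \emph{rim} of a box consists of its first and last rows and columns. The rim of a cylinder $\Z_N\times[y_1,y_2]$ consists of its first and last rows. A \emph{wall} is an arbitrary subset of the rim. It defines the hard hexagon measure in which the sites of the wall are kept empty. Conditioning on the outside of a box acts on the box through a wall.

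The \emph{overlap} of two laws is one minus their total variation distance. If every member of one family of laws has overlap at least $\delta$ with every member of another, then the same holds for mixtures of the two families.

The only input from the exact solution is the following statement, proved in Section \ref{sec:4}.

\begin{thm}\label{thm:cyl}
There are $N_0\ge3$ and $C_0$ with the following property. For any two walls in a cylinder of circumference $N\ge N_0$, the two joint laws of all rows at distance at least $C_0\log^2N$ from the rim have overlap at least $7/8$.
\end{thm}

We put $h(L)=\lceil C_0\log^2(L+N_0)\rceil$.

\subsection{Strips}
We say that \emph{condition $\mathbf M(L,h,\delta)$} holds if the following is true. Take a box with at most $L$ columns, two walls that agree outside its first and last rows, and a row at distance at least $h$ from these two rows. Then the two laws of this row have overlap at least $\delta$. By conditioning, it suffices to check the middle row of boxes with exactly $2h+1$ rows.

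\begin{lem}\label{lem:iter}
Assume $\mathbf M(L,h,\delta)$. If two walls in a box with at most $L$ columns agree above the row $y$, then the two laws of the configuration above the row $y+d$ are at total variation distance at most $(1-\delta)^{d/(h+1)-2}$.
\end{lem}
\begin{proof}
Read upwards, the rows form a Markov chain. From the row $y$ on, its transition probabilities are the same for both walls. Given a row $y'\ge y$, the part above it is a box whose wall depends on that row only in its first row. So the $h+1$ steps after $y'$ contract total variation by the factor $1-\delta$, provided that the row $y'+2h+1$ is in the box. If the row $y+d$ is in the box, this can be used at least $d/(h+1)-2$ times before reaching it.
\end{proof}

The lattice is invariant under $u\mapsto-u$ and under exchange of the coordinates. Hence the lemma also holds downwards, leftwards and rightwards.

\begin{lem}\label{lem:first}
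Condition $\mathbf M(L,h(L),e^{-Ch(L)})$ holds for all $L$.
\end{lem}
\begin{proof}
Take a box with $2h+1$ rows, where $h=h(L)$, and walls $\Gamma_1,\Gamma_2$ with measures $\mu_1,\mu_2$. Add $N_0$ columns and close the box into a cylinder. Let $\nu_i$ be the measure on the cylinder whose wall is the part of $\Gamma_i$ in the first and last rows. Let $Z$ consist of the added columns and the remaining part of $\Gamma_i$. The set $Z$ does not depend on $i$, and $|Z|\le Ch$.

The measure $\mu_i$ is $\nu_i$ conditioned on $Z$ being empty. Let $\nu_i'$ be the image of $\nu_i$ under erasing the particles in $Z$. If $\sigma$ is empty on $Z$, then
\[
\nu'_i(\sigma)\le(1+z)^{|Z|}\nu_i(\sigma)\le(1+z)^{|Z|}\mu_i(\sigma).
\]
By Theorem \ref{thm:cyl}, the laws of the middle row under $\nu_1,\nu_2$, and hence under $\nu'_1,\nu'_2$, have overlap at least $7/8$. Under $\mu_1,\mu_2$ the overlap is therefore at least $\frac78(1+z)^{-|Z|}$.
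\end{proof}

This overlap is smaller than any power of $L$. It improves greatly when the lemma is used in both directions.

\begin{lem}\label{lem:second}
Condition $\mathbf M(L,2h(L),\delta_L)$ holds with $\delta_L=L^{-o(1)}$ as $L\to\infty$.
\end{lem}
\begin{proof}
Put $h=h(L)$ and $\ell=\lceil\exp((\log\log L)^3)\rceil$. For large $L$ we have $h(3\ell)\le h$ and $e^{-Ch(3\ell)}=L^{-o(1)}$. Take a box with $4h+1$ rows. If it has at most $3\ell$ columns, Lemma \ref{lem:first} suffices.

Otherwise, call the middle $2h+1$ rows the \emph{band}. It consists of a left \emph{gap} and a right gap, each with $\ell$ columns, and a central part $R$. Define $\mu_i$ and $\nu_i$ as in the previous proof. Conditioning on the added columns writes $\nu_i$ as a mixture of measures on the box. Their walls agree with $\Gamma_i$ outside the first and last columns.

Apply Lemmas \ref{lem:first} and \ref{lem:iter} horizontally, once from each side. The width is now $4h+1$, and $h(4h+1)=O((\log\log L)^2)$. So a change of the wall in the first and last columns changes the law in $R$ by at most
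\[
2\exp\bigl(-\ell\,e^{-O((\log\log L)^2)}\bigr)=o(1).
\]
Thus the laws of $R$ under $\mu_i$ and $\nu_i$ differ by $o(1)$. By Theorem \ref{thm:cyl}, the laws of $R$ under $\mu_1$ and $\mu_2$ have overlap at least $1/2$.

Now condition both measures on the same configuration in $R$, and on arbitrary configurations outside the band. The two gaps become independent. In each gap, the two walls agree outside its first and last rows. By Lemma \ref{lem:first}, the middle rows can be made to agree in both gaps with probability at least $e^{-2Ch(\ell)}$. The total overlap is at least $\frac12e^{-2Ch(\ell)}=L^{-o(1)}$.
\end{proof}

\subsection{Reduction of the main theorem}
\begin{lem}\label{lem:site}
Let $L$ be large and $k=\lceil L^{1/4}\rceil$. Let $B$ be a box with both sides at most $L$, and let $\eta,\eta'$ differ only at a site $u'\notin B$. Then $\mu_B^\eta$ and $\mu_B^{\eta'}$ can be coupled so that, with probability at least $1-L^{-3}$, they agree at all sites at distance more than $k$ from $u'$.
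\end{lem}
\begin{proof}
The two walls differ only within distance $1$ of $u'$. Condition on the rows within distance $1$ of $u'$. The parts above and below them are then independent. By Lemmas \ref{lem:iter} and \ref{lem:second}, the joint law of the rows at distance more than $k$ from $u'$ depends on the conditioning by at most $\exp(-L^{1/4-o(1)})$. Couple these rows optimally. When they agree, the remaining rows form a box with two walls that again differ only near $u'$. Repeat the argument in this box with columns in place of rows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:cyl}]
Fix $L$ so large that Lemma \ref{lem:site} holds and
\begin{equation}\label{Lbig}
8L(2k+1)^2+8\le L^2/2.
\end{equation}
Run the chain of Corollary \ref{cor}(i) for $\eta$ and for $\eta'$, choosing the same square $S$ in both. The set $S\cap\Lambda$ is a box. Pass from one of its two boundary conditions to the other by changing one site at a time, and compose the couplings of Lemma \ref{lem:site}. This defines a Markov chain on pairs. Take a stationary law for it. Its marginals are $\mu_\Lambda^\eta$ and $\mu_\Lambda^{\eta'}$, since each single chain is irreducible.

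Let $p_u$ be the probability of a disagreement at $u$. Each site lies in $L^2$ squares. If $d(u,D)>L$, stationarity gives
\[
L^2p_u\le\sum_{S\ni u}\ \sum_{u'}\bigl(1_{d(u,u')\le k}+L^{-3}\bigr)\,p_{u'},
\]
where $u'$ runs over the sites of $\Lambda\setminus S$ adjacent to $S$. A square has at most $8L$ such sites, and a site is adjacent to at most $8L$ squares that do not contain it. By \eqref{Lbig},
\[
p_u\le\tfrac12\max\{p_{u'}:u'\in\Lambda,\ d(u,u')\le L\}.
\]
Iterating gives the exponential bound. The restriction of a Gibbs measure to a box is a mixture of the $\mu_\Lambda^\eta$. Letting the box grow proves uniqueness.
\end{proof}

The same count proves Corollary \ref{cor}(i). Suppose that two configurations in $\Lambda$ differ at one site. Then $L^2$ squares remove the disagreement, while all other squares together create at most $L^2/2$ disagreements in expectation. There are at most $L^2|\Lambda|$ squares. So one step contracts the Hamming distance by the factor $1-1/(2|\Lambda|)$, and path coupling \cite{BD} applies.

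\section{Proof of the mixing on cylinders}\label{sec:4}
Sections \ref{subsec:fusion}--\ref{subsec:dress} apply to both regimes.

\subsection{Fusion}\label{subsec:fusion}
The matrix element of $t(-v)^{\mathsf T}t(v)$ between rows $(c_j)$ and $(a_j)$ is the trace of the product of the matrices $\cL(a_j,c_j;a_{j+1},c_{j+1})$, where
\[
\cL(a,c;a',c')_{bb'}=W(a,a',b',b|v)\,W(c,c',b',b|-v).
\]
The index $b$ takes the values $0,1$ if $a=c=0$, and only the value $0$ otherwise; likewise for $b'$. Let $e_b$ be the corresponding unit vectors. We use the basis
\[
u_{00}=e_0-e_1,\quad u_{01}=e_0,\quad u_{10}=e_0;\qquad u'_{00}=e_0,\quad u'_{11}=e_0,
\]
where the subscript is $(a,c)$. By Lemma \ref{lem:local}(i), every column of $\cL(a,a;a',c')$ has sum $\delta_{a'c'}$. Hence, in this basis,
\begin{equation}\label{tri}
\cL=\begin{pmatrix}F&B\\0&I\end{pmatrix},\qquad I(a,c;a',c')=\delta_{ac}\delta_{a'c'}.
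\end{equation}
Here $F(a,c;a',c')$ is the coefficient of $e_0$ in $\cL(a,c;a',c')u_{a'c'}$.

\begin{lem}\label{lem:fusion}
$F(a,c;a',c')=-(-\tau)^{a-a'}\tau^{3(c-c')/2}\,W(a,a',c',c|v+2)$.
\end{lem}
\begin{proof}
Write $\omega_i'=\omega_i(-v)$. The values of $F/(r(v)r(-v))$, listed by $(a,a',c',c)$, are
\begin{gather*}
0000:\ \omega_1\omega_1'-\omega_2\omega_2',\qquad
1000:\ \omega_2\omega_1'-\omega_4\omega_2',\qquad
0001:\ \omega_1\omega_2'-\omega_2\omega_4',\\
0100:\ \omega_3\omega_1',\qquad0010:\ \omega_1\omega_3',\qquad
1010:\ \omega_2\omega_3',\qquad0101:\ \omega_3\omega_2'.
\end{gather*}
The first three factorize by \eqref{id1} and \eqref{id2}. Use $r(v+2)=r(v)r(-v)[v]/[1]$. The ratios $F/W(\,\cdot\,|v+2)$ are then, in the same order, $-1$, $\tau$, $-\tau^{3/2}$, $\tau^{-1}$, $-\tau^{-3/2}$, $\tau^{-1/2}$ and $\tau^{1/2}$.
\end{proof}

Taking the trace around the ring and using \eqref{adj}, we recover the relation of Baxter and Pearce,
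\begin{equation}\label{BP}
t(v-1)\,t(v)=1+(-1)^Nt(v+2).
\end{equation}

\subsection{The particle number}
Regard $\cH$ as a subspace of $(\C^2)^{\otimes N}$. An operator on the latter space is \emph{localized at $j$} if it is a sum $\sum_{k\ge0}O_k$, where $O_k$ acts only on the sites within distance $k$ of $j$ and $\|O_k\|\le Ce^{-ck}$. An \emph{interaction} is a sum over $j$ of self-adjoint operators localized at $j$, each of which preserves $\cH$. The constants are always understood to be independent of $N$ and $j$.

Fix a regime and a number $s_0<1$. For imaginary $v$, with $\zeta=e^{i\varphi}$, define
\begin{equation}\label{Ndef}
\cN(s)=\nu N+\frac1{2\pi i}\int_0^{2\pi}t^{-1}\frac{\partial t}{\partial\varphi}\,d\varphi .
\end{equation}

\begin{prop}\label{prop:N}
For large $N$ and all $s\in[0,s_0]$, the operator $\cN(s)$ is well defined and self-adjoint, and has integer spectrum. For $s>0$ it commutes with all $t(v)$, and $\cN(0)=\cN_0$. Both $\cN$ and $\partial_s\cN$ are restrictions to $\cH$ of translation invariant interactions, which are continuous in $s$ and have constants independent of $s$.
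\end{prop}
\begin{proof}
Let $F^{(k)}$ be the matrix of an open row of $k$ faces with weight $F$. Let $\|F^{(k)}\|$ be the largest of its norms over the $3\times3$ choices of end edges. Then $\|F^{(k+k')}\|\le3\|F^{(k)}\|\,\|F^{(k')}\|$.

For $s>0$ and imaginary $v$, Lemmas \ref{lem:small} and \ref{lem:fusion} show that $\|F^{(k)}\|\to0$. At $s=0$ we have $F(a,c;a',c')=0$ unless $a'=c'=0$, and $F(0,0;0,0)=1-1=0$. So $F^{(2)}=0$. Thus at every point of $[0,2\pi]\times[0,s_0]$ some $\|F^{(k)}\|$ is less than $1/6$, and this is an open condition. By compactness, and then by the Leibniz rule,
\begin{equation}\label{Fdec}
\|F^{(k)}\|+\|\partial_sF^{(k)}\|\le Ce^{-ck}
\end{equation}
uniformly in $\varphi$ and $s$.

On the imaginary axis $t^*=t(-v)^{\mathsf T}$. By \eqref{tri} and \eqref{Fdec}, the matrix $t^*t-1$ and its $s$-derivative are $O(e^{-cN})$. So $t$ is invertible for large $N$. On a common eigenvector of the $t(v)$, the operator $\cN-\nu N$ acts by the winding number of the eigenvalue. This proves the assertions on the spectrum and on commutation. The value at $s=0$ is given by \eqref{N0}.

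Next, $t^*\partial_\varphi t$ is a sum over $j$ of traces in which the $j$-th factor $\cL$ is replaced by a matrix $\dot\cL$, obtained by differentiating the lower face. Expand such a trace by \eqref{tri}. Reading from $j$ to the right, we meet one of the words
\[
\dot\cL_{22}\,I\cdots I,\qquad
\dot\cL_{21}\,F^{(k)}B\,I\cdots I,\qquad
\dot\cL_{11}\,F^{(N-1)},
\]
where the subscripts denote blocks. A word of the second kind acts on $k+3$ consecutive sites and does not change the two outer spins. Extended by zero on inadmissible strings, it is an operator on these sites such that it and its adjoint preserve $\cH$. Its norm, and that of its $s$-derivative, are at most $Ce^{-ck}$. The first word is treated in the same way.

The words that go around the whole ring are $O(e^{-cN})$, together with their $s$-derivatives. So is the difference
\[
t^{-1}\partial_\varphi t-t^*\partial_\varphi t=\bigl((t^*t)^{-1}-1\bigr)t^*\partial_\varphi t .
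\]
Extend these terms by zero on $\cH^\perp$, and share them equally among the sites $j$. Integrating over $\varphi$ and taking self-adjoint parts gives the required interactions.
\end{proof}

\subsection{Change of basis}\label{subsec:dress}
We use the following standard consequence of the Lieb--Robinson bound for exponentially decaying interactions \cite[Sections 3--5]{NSY}. Let a continuous family of interactions generate a unitary $V$ in a time at most $\alpha_0$. If $O$ is localized at $j$, then so is $VOV^*$. The new constants depend only on $\alpha_0$ and on the constants of $O$ and of the interactions.

\begin{prop}\label{prop:U}
For $0<s\le s_0$ and large $N$ there is a translation invariant unitary $U$ on $(\C^2)^{\otimes N}$, preserving $\cH$, with the following properties.
\begin{enumerate}
\item $\cN(s)=U\cN_0U^*$ on $\cH$.
\item If $O$ acts on the site $j$ and $\|O\|\le1$, then $UOU^*$ is localized at $j$.
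\item $U\psi^0=\psi$.
\end{enumerate}
\end{prop}
\begin{proof}
Using the interactions of Proposition \ref{prop:N}, put
\[
K(\alpha)=e^{i\alpha\cN}(\partial_s\cN)e^{-i\alpha\cN},\qquad
A(s)=\frac1{2\pi}\int_0^{2\pi}\alpha K(\alpha)\,d\alpha .
\]
By the Lieb--Robinson bound, $A(s)$ is an interaction. On $\cH$ we have $e^{2\pi i\cN}=1$ for every $s$. Differentiating this in $s$ gives $\int_0^{2\pi}K(\alpha)\,d\alpha=0$. An integration by parts now yields, on $\cH$,
\[
i[\cN,A]=\frac1{2\pi}\int_0^{2\pi}\alpha K'(\alpha)\,d\alpha=K(2\pi)=\partial_s\cN .
\]
Solve $\partial_sU=-iAU$ with $U(0)=1$. Then $U^*\cN U$ is constant on $\cH$, which is (i). A second use of the Lieb--Robinson bound gives (ii).

The Perron eigenvalue is simple. So $\psi$ is an eigenvector of $\cN(s)$, and it depends continuously on $s>0$. Its eigenvalue is an integer, and is therefore constant. By Lemma \ref{lem:limit} it is zero. Thus $U^*\psi$ is a translation invariant vector in the kernel of $\cN_0$, that is, a multiple of $\psi^0$. Multiplying $U$ by a phase gives (iii).
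\end{proof}

For the rest of this section we are in regime I. For an admissible set $X\subset\Z_N$, let $\psi_X$ be the image under $U$ of the row occupied exactly on $X$. Let $\sigma_j^+$ be the operator that fills the site $j$. Then
\begin{equation}\label{basis}
\psi_X=\prod_{j\in X}a_j\,\psi,\qquad a_j=U\sigma_j^+U^*,\qquad\cN\psi_X=|X|\,\psi_X .
\end{equation}
The $\psi_X$ form an orthonormal basis of $\cH$, and $a_j$ is localized at $j$.

\subsection{Eigenvalues}
\begin{prop}\label{prop:eig}
There is $\theta<1$ such that, for large $N$ and every $n$, the norm of $P$ on the eigenspace $\cN=n$ is at most $\theta^n$. Moreover $\lambda=\Xi^N(1+O(e^{-cN}))$.
\end{prop}
\begin{proof}
Take a common eigenvector with $\cN=n$, and write $t(v)$ for its eigenvalue. The strip $0\le\re v\le3/2$ covers the annulus $|x|^3\le|\zeta|\le1$. In the annulus the only poles of $W$ are simple poles at $\zeta=x^2$ and $\zeta=x$, that is, at $v=1$ and $v=(1+\varpi)/2$. The function
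\[
\beta=\zeta\,\frac{E_6(x^2/\zeta)\,E_6(x/\zeta)}{E_6(x^2\zeta)\,E_6(x\zeta)}
\]
is holomorphic in the annulus, and its only zeros there are simple zeros at these two points. It has modulus one on both boundary circles and winding number one on the unit circle. So $f(v)=\beta^Nt(v)$ is holomorphic in the annulus, with winding number $n$ on the unit circle. The table in Section \ref{subsec:limit} gives
\[
\lim_{v\to1}|\beta r\omega_1|=\frac{E(x^2)^3\,Q(x^6)^3\,E_6(x)}{E(x)^2\,Q(x^5)^3\,Q(x^2)\,E_6(x^3)}=\frac1\Xi .
\]
By \eqref{Tt}, the corresponding eigenvalue of $T$ has modulus $\Xi^N|f(1)|$.

Write $\epsilon=e^{-cN}$. We record three facts.

(a) The function $|f|$ is invariant under $v\mapsto(3+\varpi)/2-\bar v$, which exchanges the two boundary circles. For $|t|$ this follows from \eqref{adj} and the period $\varpi_0$. For $|\beta|$ it holds because the two zeros are exchanged.

(b) On $\re v=0$ we have $|f|^2=t(v-1)t(v)=1+O(\epsilon)$, by \eqref{BP} and Lemma \ref{lem:small}. By (a) and the maximum principle, $|f|\le1+C\epsilon$ in the whole annulus.

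(c) The function $f$ has no zero with $0\le\re v\le1/4$. Indeed, there the right side of \eqref{BP} is close to $1$, and $t(v-1)$ is finite.

Let $m(\xi)$ be the mean of $\log|f|$ on the circle $\re v=\xi$. By Jensen's formula $m$ is convex, and it has a corner whenever the circle passes through a zero. By (a) it is symmetric about $3/4$. By (b) and (c),
\[
m(\xi)=O(\epsilon)+n\xi\log q\qquad(0\le\xi\le1/4).
\]

If $n=0$, then $m$ is constant and $f$ has no zeros. So $\log|f|$ is harmonic, and $|f(1)|=1+O(\epsilon)$. This is the case of $\psi$, and it gives the formula for $\lambda$.

If $n\ge1$, consider the nonnegative superharmonic function $\log(1+C\epsilon)-\log|f|$. Its mean on the circle $\re v=1/4$ is at least $\frac n4\log(1/q)$. In the annulus $1/4<\re v<3/2$, the harmonic measure seen from $v=1$ has density bounded below on this circle. Hence $|f(1)|\le(1+C\epsilon)e^{-cn}$. Divide by the value for $\psi$ and take $N$ large.
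\end{proof}

\subsection{Positive vectors}
\begin{lem}\label{lem:fe}
If two admissible rows differ at $k$ sites, then the ratio of the values of $\psi$ on them is at most $C^k$.
\end{lem}
\begin{proof}
It suffices to compare a row $\sigma$ with an admissible row $\sigma^+$ obtained by adding a particle at $j$. The equation $T^{\mathsf T}\psi=\lambda\psi$ reads
\[
\lambda\psi(\sigma)=z^{|\sigma|/2}\sum_{\sigma'\text{ compatible with }\sigma}z^{|\sigma'|/2}\psi(\sigma').
\]
The sum for $\sigma^+$ has fewer terms, so $\psi(\sigma^+)\le z^{1/2}\psi(\sigma)$. A row $\sigma'$ compatible with $\sigma$ but not with $\sigma^+$ has a particle at one of two sites. Erasing it makes the row compatible with $\sigma^+$. By the inequality just proved, the old term is at most $z$ times the new one. Hence $z^{1/2}\psi(\sigma)\le(1+2z)\psi(\sigma^+)$.
\end{proof}

\begin{prop}\label{prop:hyp}
There are $\gamma\in(0,1)$ and $K$ such that, for large $N$, every $m\ge1$ and every vector $\phi\in\cH$ with nonnegative entries,
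\[
\|P^m\phi\|\le\exp(NK^2\theta^{2m})\,\langle\phi,\psi\rangle^\gamma\,\|\phi\|^{1-\gamma}.
\]
The same holds for $P^{\mathsf T}$.
\end{prop}
\begin{proof}
Let $O$ act on a set of at most $k$ sites, not necessarily consecutive. By Lemma \ref{lem:fe}, $|(O\psi)(\sigma)|\le e^{C_1k}\|O\|\psi(\sigma)$ for every admissible $\sigma$. Since $\phi\ge0$, for any $\gamma\in(0,1)$ we get
\[
|\langle\phi,O\psi\rangle|\le\|O\|\min\bigl(e^{C_1k}\langle\phi,\psi\rangle,\|\phi\|\bigr)
\le\|O\|\,e^{\gamma C_1k}\langle\phi,\psi\rangle^\gamma\|\phi\|^{1-\gamma}.
\]
In \eqref{basis} expand each $a_j$ into operators acting on at most $2k+1$ sites, with norms at most $Ce^{-ck}$. Choose $\gamma$ so small that
\[
K=\sum_{k\ge0}Ce^{-ck+\gamma C_1(2k+1)}<\infty .
\]
Then $|\langle\phi,\psi_X\rangle|\le K^{|X|}\langle\phi,\psi\rangle^\gamma\|\phi\|^{1-\gamma}$ for every $X$. Since $P$ commutes with $\cN$, Proposition \ref{prop:eig} gives
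\[
\|P^m\phi\|^2\le\sum_X\theta^{2m|X|}|\langle\phi,\psi_X\rangle|^2
\le(1+K^2\theta^{2m})^N\langle\phi,\psi\rangle^{2\gamma}\|\phi\|^{2-2\gamma}.
\]
As $P$ is normal, $\|(P^{\mathsf T})^m\phi\|=\|P^m\phi\|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cyl}}
Let $\phi\ge0$ be normalized by $\langle\phi,\psi\rangle=1$. This normalization is preserved by $P$ and $P^{\mathsf T}$. By Lemma \ref{lem:fe} all entries of $\psi$ are at least $e^{-CN}$, so $\log\|\phi\|\le CN$. Choose $m=O(\log N)$ with $NK^2\theta^{2m}\le1$. Proposition \ref{prop:hyp} becomes
\[
\log\|P^m\phi\|\le(1-\gamma)\log\|\phi\|+1 .
\]
After $O(\log N)$ repetitions the norm is at most $e^{2/\gamma}$. On the orthogonal complement of $\psi$ the norm of $P$ is at most $\theta$. So, given $\epsilon>0$, there is $C_0$ such that
\[
\|P^h\phi-\psi\|\le\epsilon\qquad(h\ge C_0\log^2N),
\]
uniformly in $\phi$. The same holds for $P^{\mathsf T}$.

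A wall in an end row of the cylinder corresponds to the nonnegative vector equal to $z^{|\sigma|/2}$ on the rows that avoid the wall, and to zero elsewhere. Hence the joint law of the central rows $\sigma^0,\dots,\sigma^k$ is proportional to
\[
\phi_+(\sigma^k)\,P_{\sigma^k\sigma^{k-1}}\cdots P_{\sigma^1\sigma^0}\,\phi_-(\sigma^0),\qquad\|\phi_\pm-\psi\|\le\epsilon .
\]
Replacing $\phi_\pm$ by $\psi$ gives a probability measure that does not depend on the wall. Since $\|P\|=1$, this replacement changes the weights by at most $3\epsilon$ in $\ell^1$. A small $\epsilon$ proves Theorem \ref{thm:cyl}, and with it Theorem \ref{thm:main}.\qed

\medskip
It remains to note Corollary \ref{cor}(ii). By Proposition \ref{prop:eig} the pressure is $\log\Xi$. The Gibbs measure is unique, so the pressure is differentiable in $\log z$ and its derivative is the density of that measure \cite[Chapter 16]{G}. The estimate now follows from Theorem \ref{thm:main}.

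\section{The ordered phase}\label{sec:5}
In this section we are in regime II, and we prove Theorem \ref{thm:ord}.

\subsection{An oscillating correlation}
Take $U$ from Proposition \ref{prop:U}. The operator $b_j=U\sigma_jU^*$ is a projection localized at $j$, and it is the translate of $b_0$. Since $\psi=U\psi^0$,
\begin{equation}\label{osc}
\langle\psi,b_0b_n\psi\rangle=\begin{cases}1/3&\text{if }3\mid n,\\0&\text{otherwise.}\end{cases}
\end{equation}
Choose $k$ independent of $N$, and an operator $O$ acting on the sites $-k,\dots,k$, such that $\|O-b_0\|\le1/100$. Let $O_n$ be its translate by $n$.

Let $\mu_N$ be the measure on the infinite cylinder in which consecutive rows $\sigma^0,\dots,\sigma^l$ have probability
\[
\psi(\sigma^l)\,P_{\sigma^l\sigma^{l-1}}\cdots P_{\sigma^1\sigma^0}\,\psi(\sigma^0).
\]
The operator $O$ need not be diagonal, but it can be replaced by an ordinary observable.

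\begin{lem}\label{lem:obs}
There is a function $g$ of the spins in $[-k-2,k+2]\times[0,2]$, depending linearly on $O$ and not otherwise on $N$, such that
\[
\langle\psi,OO_n\psi\rangle=\mu_N(g\,g_n)\qquad(2k+6<n<N-2k-6).
\]
Here $g_n$ is the horizontal translate of $g$ by $n$.
\end{lem}
\begin{proof}
The left side is the sum, over admissible rows, of
\[
\psi(\sigma^2)\,P_{\sigma^2\sigma^1}P_{\sigma^1\sigma'}\,(OO_n)_{\sigma'\sigma^0}\,\psi(\sigma^0).
\]
In each nonzero term, forget $\sigma'$ and erase the particles of $\sigma^1$ within distance $k+1$ of the columns $0$ and $n$. What remains is an admissible configuration of three rows. The ratio of the term to the $\mu_N$-probability of this configuration is a product of two factors, one for each of the two windows. Each factor is a matrix element of $O$ times a power of $z^{1/2}$.

Given the remaining configuration, the forgotten spins are chosen independently in the two windows. The allowed choices depend only on the spins within horizontal distance $k+2$ of $0$ and of $n$, respectively. Let $g$ be the sum of the first factor over the allowed choices, and let $g=0$ if there is a particle in the erased part of the middle row.
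\end{proof}

\subsection{Proof of Theorem \ref{thm:ord}}
Let $N\to\infty$ along a subsequence of multiples of $3$ for which $O$ and $\mu_N$ converge. The limit $\mu$ is a translation invariant Gibbs measure. By \eqref{osc} and Lemma \ref{lem:obs}, for all large $n$ the number $\mu(g\,g_n)$ is within $1/20$ of $1/3$ if $3\mid n$, and within $1/20$ of $0$ otherwise.

If $\mu$ were the only Gibbs measure, it would be trivial on the tail $\sigma$-algebra. Then $\mu(g\,g_n)$ would converge to $\mu(g)^2$ \cite[Chapter 7]{G}. This is a contradiction.\qed

\end{document}
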